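\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\HH{\mathcal H}
\def\im{\operatorname{Im}}
\def\diam{\operatorname{diam}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Boundaries of rotation domains]{Hausdorff measure of the boundaries of Siegel disks and Herman rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
By results of Graczyk, Jones and Zhang, the boundary of a bounded type Siegel disk of a rational map has Hausdorff dimension greater than $1$. We show that the boundary of a Siegel disk or Herman ring of any rational map has dimension exactly $1$ if the rotation number fails Herman's condition. In fact it has measure zero for the gauge function $t/(\log(1/t))^s$ whenever $s>1$. We also show that this fails for $s=1$.
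\end{abstract}
\maketitle

\section{Introduction and main results}
Let $f$ be a rational map of degree at least $2$. A periodic Fatou component $U$ of $f$ is a \emph{rotation domain} if its first return map is conformally conjugate to an irrational rotation $z\mapsto e^{2\pi i\alpha}z$ of a disk or an annulus. Accordingly $U$ is called a \emph{Siegel disk} or a \emph{Herman ring}, and $\alpha$ is its \emph{rotation number}; see~\cite{Milnor} for background.

Two classes of irrational numbers govern the theory. The \emph{Brjuno numbers} are those for which all germs with multiplier $e^{2\pi i\alpha}$ are linearizable~\cite{Yoccoz95}. The \emph{Herman numbers} form the smaller class for which all analytic circle diffeomorphisms with rotation number $\alpha$ are analytically linearizable~\cite{Yoccoz02}. It is now known that the rotation number of every rotation domain of a rational map is a Brjuno number. See Dudko, Luo and Zhang~\cite{DLZ} for polynomials, Geyer~\cite[Theorem~1.1]{Geyer} for Siegel disks of rational maps, and~\cite[Corollary~1]{Terms} for both kinds of domain.

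Much less is known about the size of $\partial U$. Siegel disks of bounded type are quasidisks by a theorem of Zhang~\cite{Zhang}, and their boundaries have dimension greater than $1$ by Graczyk and Jones~\cite{GJ}. Most other results concern the polynomials $e^{2\pi i\alpha}z+z^2$. For these $\partial U$ can be smooth~\cite{ABC} or have prescribed regularity~\cite{BC}. It is a Jordan curve for almost every $\alpha$~\cite{PZ} and for $\alpha$ of high type~\cite{Cheraghi,SY}. Lim~\cite{Lim} proved that the postcritical set, which contains $\partial U$, always has zero area. On the other hand, Cheraghi, DeZotti and Yang~\cite{CDY} showed that the postcritical set has dimension $2$ if $\alpha$ is of high type and not a Herman number. This leaves open how large $\partial U$ itself is for such $\alpha$. For general rational maps with non-Herman rotation number we know of no earlier upper bound, not even zero area.

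Here we settle the non-Herman case for all rational maps. Put
\[
h_s(t)=\frac{t}{(\log(1/t))^s}.
\]
\begin{theorem}\label{thm1}
Let $U$ be a rotation domain of a rational map whose rotation number is not a Herman number. Then $\HH^{h_s}(\partial U)=0$ for all $s>1$. In particular, $\partial U$ has Hausdorff dimension $1$.
\end{theorem}
The condition $s>1$ cannot be weakened.
\begin{theorem}\label{thm2}
Suppose that the partial quotients of $\alpha$ satisfy $a_n\to\infty$ and $\log a_{n+1}\asymp\sqrt{a_n}$. Then $\alpha$ is a Brjuno number but not a Herman number, and $\HH^{h_1}(\partial U)=\infty$ for every rotation domain $U$ of a rational map with rotation number $\alpha$.
\end{theorem}
On the way we prove the following statement, which is part of a conjecture recorded in~\cite[Conjecture~III]{DLZ}.
\begin{theorem}\label{thm3}
Under the hypotheses of Theorem~\ref{thm1}, the first return map is injective near each component of $\partial U$. In particular, it has no critical point on $\partial U$.
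\end{theorem}

A few words on the method. We enclose $\overline U$ in a sequence of disks on which suitable iterates $f^q$ are close to the identity. The coordinate changes between consecutive disks behave partly like exponential maps and partly like linear maps, as in the renormalization schemes of~\cite{Yoccoz95,Yoccoz02,Cheraghi}. To control them we use that $f^q$ has only $O(q)$ critical values. This count is also the basis of Geyer's estimate~\cite{Geyer} for inverse branches close to the identity. Some global input is to be expected, since hedgehogs of general germs can have positive area~\cite{Biswas}.

We then show that the coordinates of a point of $\partial U$ cannot keep escaping at nearly maximal speed, because they would then stay ahead of those of a point of $U$. This is a head start argument in the sense of~\cite{AO,RRRS}. Hence they keep falling into thin strips. Covering by thin strips is Karpi\'nska's method~\cite{Karpinska} for the hairs of exponential Julia sets. It was refined by Karpi\'nska and Urba\'nski~\cite{KU} and by Bergweiler and Wang~\cite{BW}, who proved that the hairs without endpoints have $\HH^{h_s}$-measure zero for $s>1$. The measure used for Theorem~\ref{thm2} is of the kind constructed in~\cite{KU,BW}.

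Section~\ref{prelim} contains preliminaries. The disks are constructed in section~\ref{disks} and compared in section~\ref{compare}, where Theorem~\ref{thm3} is proved. Sections~\ref{upper} and~\ref{lower} contain the proofs of Theorems~\ref{thm1} and~\ref{thm2}.

\section{Hausdorff measure and continued fractions}\label{prelim}
We write $D(z,r)$ for the open disk with center $z$ and radius $r$. The letters $c$ and $C$ stand for positive constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. We need two standard facts about the Hausdorff measure $\HH^h$ with gauge function $h$; see~\cite{Falconer}.
\begin{lemma}\label{measure}
If $\sum_i h(\diam A_i)<\infty$, then the set of points lying in infinitely many $A_i$ has $\HH^h$-measure zero. If a compact set $Y$ carries a probability measure $\mu$ with $\mu(D(z,t))=o(h(t))$ as $t\to0$ for all $z\in Y$, then $\HH^h(Y)=\infty$.
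\end{lemma}

Let $\alpha_0\in(0,1)$ be the fractional part of $\alpha$ and $\alpha_{n+1}=1/\alpha_n-a_{n+1}$, where $a_{n+1}=\lfloor1/\alpha_n\rfloor$. The convergents $p_n/q_n$ satisfy $\beta_n:=|q_n\alpha-p_n|=\alpha_0\cdots\alpha_n$ and $\frac12\le q_n\beta_{n-1}\le1$. Hence
\[
\theta_n:=q_n\beta_n\in[\alpha_n/2,\alpha_n].
\]
The number $\alpha$ is a Brjuno number if the sums
\[
B_n=\frac1{\beta_{n-1}}\sum_{j\ge n}\beta_{j-1}\log\frac1{\alpha_j}
\]
are finite. Put $E_n(x)=e^x$ for $x\le\log(1/\alpha_n)$ and $E_n(x)=(x-\log(1/\alpha_n)+1)/\alpha_n$ otherwise. By Yoccoz~\cite[\S2.5]{Yoccoz02}, a Brjuno number fails to be a Herman number if and only if, for some $n_0$, the sequence
\[
x_{n_0}=0,\qquad x_{n+1}=E_n(x_n)
\]
satisfies $x_n<B_n$ for all $n\ge n_0$. We assume this from now on. Then $x_{n+1}\ge x_n+1$ and $\xi_n:=\beta_{n-1}x_n\to0$. The definition of $E_n$ gives
\begin{equation}\label{xi}
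\xi_n\le\xi_{n+1}+\beta_{n-1}\log\min\{x_{n+1},1/\alpha_n\}.
\end{equation}
We call $n>n_0$ \emph{resonant} if $\log(1/\alpha_n)\ge\sqrt{x_n}$.
\begin{lemma}\label{arith}
There are infinitely many resonant indices. If $n<m$ are large consecutive ones, then
\[
x_m\ge x_{n+1}\ge e^{\sqrt{x_n}}\quad\text{and}\quad \xi_m\ge\bigl(1-Cx_{n+1}^{-1/2}\bigr)\xi_{n+1}.
\]
\end{lemma}
\begin{proof}
If $j$ is not resonant, then $x_{j+1}\ge(x_j-\sqrt{x_j})/\alpha_j$, that is, $\xi_{j+1}\ge(1-x_j^{-1/2})\xi_j$. As $\alpha_j\alpha_{j+1}\le\frac12$, the $x_j$ grow geometrically along a run of large non-resonant indices. This gives the second estimate. Since $\xi_j\to0$, it also shows that every such run is finite. The first estimate follows from $x_{n+1}\ge\min\{e^{x_n},1/\alpha_n\}$.
\end{proof}

\section{Almost periodic disks}\label{disks}
Passing to an iterate, we assume that $f(U)=U$. We first put Siegel disks and Herman rings on the same footing. Fix a component $\Lambda$ of $\partial U$ and an invariant circle $\gamma\subset U$, and let $W$ be the side of $\gamma$ containing $\Lambda$. After a M\"obius conjugation, $W$ is bounded. Replacing $\alpha$ by $-\alpha$ if necessary, we identify $U\cap W$ with $\{0<\im\zeta<t_0\}/\Z$ so that $f$ becomes $\zeta\mapsto\zeta+\alpha$.

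Glue the half-cylinder $\{\im\zeta\ge t_0\}/\Z$, with its end point $o$, to $W$ along $\gamma$. The result is a Riemann sphere $S$, which we normalize by $o=\infty$. It contains the disk $V=\{\im\zeta>0\}/\Z\cup\{o\}$, and $\partial V=\Lambda$. We write $g_V=\im\zeta$ and $A=\{g_V>t_0/2\}$. Here and below heights equal $+\infty$ at $o$.

On $S$ we regard $f$ as defined on $V\cup(W\cap f^{-1}(W))$, acting on $V$ as the rotation. By Montel's theorem, every neighborhood of a point of $\Lambda$ contains a disk that some iterate maps outside $\overline W$. We call this an \emph{exit disk}. In $S$, all high iterates are undefined on it. Euclidean distances refer to $S$, except in the proof of Lemma~\ref{extend}. The coordinates of $S$ and $W$ are bi-Lipschitz equivalent near $\Lambda$.

Fix a small absolute constant $\eta>0$. Let $p/q$ be a convergent of $\alpha$ and $\theta=q|q\alpha-p|$. Given a simply connected domain $\Omega\subset S$ containing $o$, let
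\[
\Phi\colon\{\im w>0\}/q\Z\to\Omega\setminus\{o\}
\]
be conformal. We call $w$ the \emph{chart} and $y=\im\Phi^{-1}$ the \emph{height} of $\Omega$. Thus $2\pi y/q$ is the Green function with pole at $o$. We say that $\Omega$ is a \emph{$q$-disk} if the following hold.
\begin{itemize}
\item[(i)] $A\subset\Omega$ and $y\ge qg_V$ on $A$.
\item[(ii)] For $0\le j\le2q$, the iterate $f^j$ is defined and injective on $\{y>1\}$, maps it into $\Omega$, and satisfies $|y\circ f^j-y|\le\eta$ there.
\item[(iii)] Let $F(w)=w+X(w)$ be the lift of $f^q$ with $X(w)\to q(q\alpha-p)$ as $\im w\to\infty$. Then $|X|\le\eta$ for $\im w>1$.
\end{itemize}
For example, $V$ is a $q$-disk if $\theta\le\eta$. We put
\[
M(y)=\max_{\im w=y}|X(w)|.
\]
This function is non-increasing and logarithmically convex, with limit $\theta$.

For $k\in\Z$ let $j(k)\in[0,q)$ satisfy $j(k)p\equiv k$ modulo $q$. Let $T_k$ be the lift of $f^{j(k)}$ with $T_k(w)-w\to k+j(k)(q\alpha-p)$. This limit differs from $k$ by less than $\theta$, and every lift of an iterate $f^j$ with $j<q$ is one of the $T_k$.
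\begin{lemma}\label{basic}
For $\im w\ge3$ we have, with absolute constants,
\[
T_k'(w)=1+O(\eta),\qquad T_{k+1}(w)-T_k(w)=1+O(\eta),
\]
and $X(T_k(w))=X(w)(1+O(\eta))$.
\end{lemma}
\begin{proof}
The first estimate holds even for $\im w\ge2$, because $|\im(T_k(w)-w)|\le\eta$. The last one follows from it, since $X(T_k(w))=T_k(w+X(w))-T_k(w)$. Next, $T_k\circ T_1$ equals $T_{k+1}$ or $F\circ T_{k+1}$. Hence
\[
T_{k+1}(w)-T_k(w)=(T_1(w)-w)(1+O(\eta))+O(\eta).
\]
Summing over $0\le k<q$ and using $T_q(w)=w+q$ gives $T_1(w)-w=1+O(\eta)$.
\end{proof}
In particular $T_k(w)-w=k(1+O(\eta))$, and the points $T_k(w)$ are almost equally spaced along a horizontal line. The next lemma is the place where we use that $f$ is rational.
\begin{lemma}\label{extend}
There are $\eps_0>0$ and $q_*$ with the following property. If $q\ge q_*$ and $\Omega$ is a $q$-disk with $M(3)<\eps_0$, then there is a $q$-disk $\Omega^*$ whose height satisfies $y^*\ge y+1$ on $A$.
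\end{lemma}
\begin{proof}
It suffices to take a sequence of $q$-disks with $q\to\infty$ and $M(3)\to0$, and to construct $\Omega^*$ along a subsequence. The symbol $o(\cdot)$ refers to this sequence and is uniform in $j$ and $k$. We use the original coordinate on $W$.

Fix a large constant $y_1$. For $k\in\Z/q\Z$ put $z_k=\Phi(T_k(iy_1))$ and $r_k=|\Phi'(T_k(iy_1))|$. By (i) the $z_k$ lie in a fixed compact subset of $W$. By Lemma~\ref{basic} and Koebe's theorem, the disks $D_k=D(z_k,r_k/20)$ are pairwise disjoint. For each $k$, so are the sets $f^j(D_k)$ with $0\le j<q$, and their diameters are $O(\max_l r_l)$. Moreover, $f^q(z)=z+o(r_k)$ on $D_k$, and
\begin{equation}\label{perm}
f^j(z_k)=z_{k+jp}+o(r_{k+jp})\quad\text{for }0\le j\le2q.
\end{equation}

\emph{Step} 1: $\max_k r_k\to0$. Otherwise there is a fixed disk $D$ such that, for infinitely many $q$, the sets $f^j(D)$ with $j<q$ are disjoint while $f^q(D)$ meets $D$. Two different values of $q$ contradict each other.

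\emph{Step} 2: \emph{univalence on large disks.} Fix $L>1$. Let $\mathcal E\subset\C$ consist of the critical values of $f^q$ and a fixed cycle of length at least $3$. Then $\#\mathcal E=O(q)$. Order the points $e_1,e_2,\dots$ of $\mathcal E$ so that each $e_i$ has the largest possible distance $s_i$ from its predecessors, with $s_1=\infty$.

For small $\delta>0$, call $e_i$ relevant for $k$ if $|e_i-z_k|<5Lr_k$ and $s_i\ge\delta r_k$. The disks of radius $\delta r_k$ about the relevant points cover $\mathcal E\cap D(z_k,4Lr_k)$. At most one relevant point has $s_i\ge10Lr_k$. As the $D_k$ are disjoint, each $e_i$ is relevant with $s_i<10Lr_k$ for only $O(L^2\log(L/\delta))$ values of $k$. Hence some $k$ has only $O(L^2\log(L/\delta))$ relevant points. We fix $\delta$ so that the diameters of the corresponding disks sum to less than $r_k/100$.

Rescale so that $z_k=0$ and $r_k=1$, and pass to a subsequence along which these disks converge. There are a circle $\sigma$ about $0$ with radius in $(2L,4L)$, and a segment from $D(0,1/30)$ to $\sigma$, which have a fixed thin neighborhood $N$ disjoint from $\mathcal E$. Let $G$ be the inverse branch of $f^q$ that is close to the identity near $0$, and continue it along $N$. It is univalent on each disk in $N$, so by Montel's theorem all these continuations tend to the identity. Different inverse branches on a disk have disjoint images. Therefore $G$ is eventually single-valued near $\sigma$.

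The inverse branches $f^j\circ G$, $0\le j\le q$, omit the chosen cycle and thus form a normal family. By Step~1 their limits, in the original coordinate, are constant. So the Jordan curves $\sigma_j=f^j(G(\sigma))$ are uniformly small and close to the points $z_l$. By uniform continuity $f$ has no pole inside $\sigma_j$. Hence it maps the inside of $\sigma_j$ conformally onto the inside of $\sigma_{j+1}$. It follows that $f^j$ is univalent on $D(z_k,Lr_k)$ for $j\le q$, and that $f^q(z)=z+o(r_k)$ there. Consequently $f^j$ is univalent on $D(z_k,Lr_k/2)$ for $j\le3q$.

For $i<q$ we have $|(f^i)'(z_k)|\asymp r_{k+ip}/r_k$. So the image of this disk under $f^i$ contains $D(z_{k+ip},cLr_{k+ip})$. Since $L$ was arbitrary, Koebe's theorem and a diagonal argument give the following, for every fixed $L$, all $k$ and all $j\le 2q$:
\begin{equation}\label{affine}
\text{on $D(z_k,Lr_k)$, }\quad f^j=\text{affine}+o(r_{k+jp})\quad\text{and}\quad f^q=\mathrm{id}+o(r_k).
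\end{equation}

\emph{Step} 3: \emph{flatness.} Let $\Pi$ be the closed polygon with vertices $z_k$ and edges $d_k=z_{k+1}-z_k$. If $y_1$ is large, $\Pi$ is a Jordan curve on which $|y-y_1|\le1$, and $|d_{k+1}/d_k-1|\le1/10$. By~\eqref{perm} and~\eqref{affine} the ratios $d_{k+1}/d_k$ differ from each other by $o(1)$. Their logarithms sum to $\pm2\pi i$, so they are $1+o(1)$. Hence
\[
f^{j(1)}(z)=z+d_k+o(r_k)\quad\text{on }D(z_k,Lr_k).
\]
If the edge $d_l$ meets this disk, we apply the formula at whichever of $k$ and $l$ has the larger scale, and obtain $d_l=d_k(1+o(1))$. So all strands of $\Pi$ near $z_k$ are almost parallel and equally oriented. But consecutive crossings of a segment by a Jordan curve have opposite orientations. Thus $\Pi$ meets $D(z_k,Lr_k)$ in a single, almost straight strand.

\emph{Step} 4: \emph{the new disk.} Put $L_1=4y_1$. Interpolate linearly between the points $z_k+itd_k$, for $-L_1-1\le t\le0$. By Step~3 this gives a $(1+o(1))$-quasiconformal embedding of a flat annulus of circumference $q$, lying on the side of $\Pi$ away from $o$. By~\eqref{perm} and~\eqref{affine}, in this parametrization $f^j$ is $o(1)$-close in $C^1$ to the translation by $jp$.

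Let $\mathcal A$ be the part where $-L_1<t<0$. Let $\Omega^*$ be the union of $\mathcal A$, $\Pi$ and the side of $\Pi$ containing $o$. By the argument principle, $f^j$ is injective on $\Omega^*$ for $j\le2q$.

Let $m$ be the maximum of $y^*$ on $\Pi$. Then $y^*\le m$ on $\mathcal A$, so $y^*=o(m)$ where $t=-L_1+o(1)$. Remove such a collar from $\Omega^*$, so that each $f^j$ maps the rest into $\Omega^*$. On the rest, the maximum principle gives $y^*\circ f^j-y^*=o(m)$. In particular, the values $y^*(z_k)$ agree up to $o(m)$. Harnack's inequality now gives $y^*\ge m/2$ on $\Pi$. Therefore
\[
\{0<y^*<m/2\}\subset\mathcal A\subset\{0<y^*<m\}.
\]
Comparing moduli yields $L_1-o(1)\le m\le2L_1+o(1)$. This proves (ii) for $\Omega^*$. It also gives $y^*\ge y+1$ on $\Pi$, hence on $A$, and so (i) holds. Finally, on the curve $y^*=1$ the lift of $f^q$ is $o(1)$-close to a translation by a multiple of $q$, by~\eqref{affine}. The multiple is $0$ because the mean displacement is $\pm\theta$. Thus (iii) follows from the maximum principle.
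\end{proof}

We call a $q$-disk \emph{extremal} if $M(3)\ge\eps_0$. For large $q$ the set $\{y>1\}$ omits a fixed exit disk, which bounds $y$ from above at a given point of $A\setminus\{o\}$. So if we start from $V$, Lemma~\ref{extend} can be applied only finitely often. Hence \emph{an extremal $q$-disk exists whenever $q$ is large and $\theta$ is small}. For such a disk we define $\tau$ by
\[
M(\tau-30)=2\theta.
\]
\begin{lemma}\label{profile}
Let $\Omega$ be an extremal $q$-disk with small $\theta$. The following hold, with constants independent of $q$ and $\Omega$.
\begin{itemize}
\item[$(a)$] $M(y)\le CM(y+1)$ for $y\ge2$. In particular $M(y)\ge ce^{-Cy}$.
\item[$(b)$] If $y=\im w\ge5$, then $\sup_{D(w,2)}|X|\ge M(y)/2$.
\item[$(c)$] $M(y-u)\ge ce^{cu}M(y)$ for $2\le y-u\le y\le\tau$. Hence $\tau\asymp\log(1/\theta)$.
\item[$(d)$] Let $y=\im w\ge20$. Every arc from $w$ to $\partial D(w,1)$ contains a point where $|X|\ge cM(y)$. The variation of $\arg X$ along any zero-free segment in $D(w,2)$ is at most $C$.
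\end{itemize}
\end{lemma}
\begin{proof}
By convexity, $M(y)/M(y+1)\le M(2)/M(3)\le\eta/\eps_0$. This is $(a)$, and $(b)$ follows from Lemma~\ref{basic}.

For $(c)$ put $t=\tau-30$, which is large by $(a)$. Suppose that $M(t-L)<4\theta$. Then $|X'|\le C\theta/L$ near the line $\im w=t$. Choose $w$ on this line with $|X(w)|=2\theta$. By Lemma~\ref{basic}, $X=X(w)+O(\eta\theta+\theta/L)$ on the whole line. This is impossible for a large absolute constant $L$, because the mean of $X$ is $\pm\theta$. So $M(t-L)\ge2M(t)$, and $(c)$ follows by convexity.

By $(a)$ and $(b)$, the functions $X(w+\cdot)/M(y)$ form a normal family on $D(0,10)$, and no limit function vanishes identically. This gives the first part of $(d)$. It also shows that on $D(w,4)$ we can write $X$ as a polynomial of bounded degree times $e^{\varphi}$, with $\varphi'$ bounded on $D(w,2)$. This gives the second part.
\end{proof}

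\section{Comparison of two disks: proof of Theorem~\ref{thm3}}\label{compare}
Let $\Omega$ be an extremal $q$-disk and $\tilde\Omega$ a $\tilde q$-disk, where $\tilde q>q$, $q$ is large, and $\theta,\tilde\theta$ are small. Objects belonging to $\tilde\Omega$ carry a tilde. Put
\[
Q=\tilde q/q,\qquad \kappa=|q\tilde p-p\tilde q|,\qquad r=1/|\nabla y|,\qquad\tilde r=1/|\nabla\tilde y|.
\]
Then $\kappa\ge1$ and $Q\theta/2\le\kappa\le2Q\theta$. Let $\Psi=\Phi^{-1}\circ\tilde\Phi$ be the change of charts, so that $|\Psi'|=\tilde r/r$. Let $\sigma$ be the value at $o$ of the harmonic function $y-\tilde y/Q$.
\begin{lemma}\label{comp}
There is a constant $K$ such that $\{\tilde y\ge K\kappa\}\subset\{y>20\}$, and the following hold on $\{\tilde y\ge K\kappa\}$.
\begin{itemize}
\item[$(a)$] $\Psi'=\pm(1+\eps)X/\kappa$, with $|\eps|\le1/10$ and a fixed sign. Here $X$ is evaluated at the image point.
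\item[$(b)$] If $y<\tau$, then $\tilde y\le C\kappa/M(y)$.
\item[$(c)$] $\max\{y,\tau\}=\sigma+\tilde y/Q+O(1)$.
\item[$(d)$] $y\ge\tilde y/Q+c\log\min\{\tilde y/\kappa,1/\theta\}-C$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{basic}, $f^q$ moves points by $\pm\kappa(1+O(\eta))$ in the chart of $\tilde\Omega$. Compute $f^q(z)-z$ in both charts, using Koebe's theorem. This gives $(a)$ wherever $y\ge K_0$ and $\tilde y\ge K_0\kappa$, for an absolute constant $K_0$.

Let $L$ be a large constant and $y_0=4L+2K_0$. We prove $(b)$ at points $z$ with $y_0\le y(z)<\tau$ and $\tilde y(z)\ge2K_0\kappa$, writing $y=y(z)$. Follow the level curve of $\tilde y$ through $z$. By Lemma~\ref{profile}$(d)$ we reach, within distance $1$ in the chart of $\Omega$, a point $z_1=\Phi(w_1)$ with $|X(w_1)|\ge cM(y)$.

Put $\rho=\min\{\tilde y(z),\tilde q/4\}$. By Koebe's theorem, $\tilde r\asymp\tilde r(z_1)$ on $D(z_1,c\rho\tilde r(z_1))$. By $(a)$, the radius of this disk is at least $c\rho M(y)r(z_1)/\kappa$. Suppose that $\rho M(y)/\kappa$ exceeds a sufficiently large multiple of $L$. Then the disk contains $\Phi(D(w_1,L))$, on which $r\asymp r(z_1)$. So $(a)$ gives $|X|\le CM(y)$ on $D(w_1,L)$, with $C$ independent of $L$. By Lemma~\ref{profile}$(b)$, $M(y-L+3)\le CM(y)$. We fix $L$ so large that this contradicts Lemma~\ref{profile}$(c)$. Thus $\rho\le C\kappa/M(y)\le CQ<\tilde q/4$, which is $(b)$.

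In particular, $\tilde y\le C\kappa$ wherever $y=y_0$. For large $K$, the connected set $\{\tilde y\ge K\kappa\}$ therefore misses the curve $y=y_0$ and lies in $\{y>y_0\}$. This proves the inclusion as well as $(a)$ and $(b)$.

To prove $(c)$, suppose first that $y(z)\ge\tau$. The points $f^{j(k)}(z)$ have the same heights as $z$, up to $\eta$, in both disks. Apply Lemma~\ref{basic} in $\tilde\Omega$ to the iterates $f^{|j(k+1)-j(k)|}$. It shows that, in the chart of $\tilde\Omega$, these points go once around the cylinder in steps of length at most $2Q$. Where $y\ge\tau-30$ we have $|\Psi'|\le5/Q$ by $(a)$. Hence $|y-y(z)|\le20$ on the entire level curve of $\tilde y$ through $z$. The maximum principle gives $\sigma=y(z)-\tilde y(z)/Q+O(1)$.

If $y(z)<\tau$, then $\tilde y(z)=O(Q)$ by $(b)$. By connectedness there is then also a point with $y=\tau$ and $\tilde y=O(Q)$. The first case gives $\sigma=\tau+O(1)$, and $(c)$ follows.

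If $y<\tau$, then $(d)$ follows from $(b)$ and Lemma~\ref{profile}$(a)$. If $y\ge\tau$, it follows from $(c)$, since $(c)$ at a point with $\tilde y=Q$ gives $\sigma\ge\tau-C$.
\end{proof}

For each large resonant $n$ choose an extremal $q_n$-disk $\Omega_n$. Denote its height by $y_n$ and put $g_n=y_n/q_n$.
\begin{proof}[Proof of Theorem~\ref{thm3}]
Fix $z\in V\setminus\{o\}$. Lemma~\ref{comp}$(d)$ with $\tilde\Omega=V$ shows that $z\in\Omega_m$ and $g_m(z)\ge g_V(z)$ for all sufficiently large resonant $m$. Hence $g_m(z)\ge\lambda_0\xi_m$ for these $m$, where $\lambda_0$ is half the constant $c$ in Lemma~\ref{comp}$(d)$.

We now descend through the resonant indices. Let $n<m$ be consecutive ones, with $n$ larger than a bound independent of $z$. Suppose that $g_m(z)\ge\lambda\xi_m$, where $\lambda_0/2\le\lambda\le\lambda_0$. By Lemma~\ref{arith}, $g_m(z)\ge\lambda'\xi_{n+1}$ with $\lambda'=\lambda(1-Cx_{n+1}^{-1/2})$. For the pair $\Omega_n,\Omega_m$ this means that
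\begin{equation}\label{high}
y_m(z)/\kappa\ge g_m(z)/(2\beta_n)\ge\lambda'x_{n+1}/2.
\end{equation}
So Lemma~\ref{comp} applies. Since $\min\{x_{n+1},1/\alpha_n\}$ is large, part $(d)$ and~\eqref{xi} give
\[
g_n(z)\ge g_m(z)+\lambda_0\beta_{n-1}\log\min\{x_{n+1},1/\alpha_n\}\ge\lambda'\xi_n.
\]
The product of the factors $1-Cx_{n+1}^{-1/2}$ over all large resonant $n$ exceeds $1/2$, so the induction continues. Hence, for all large resonant $n$,
\begin{equation}\label{inside}
\overline V\subset\{y_n\ge cx_n\}.
\end{equation}
The theorem follows, since $f$ is injective on $\{y_n>1\}$.
\end{proof}

From now on we discard finitely many resonant indices and \emph{renumber the others as $1,2,3,\dots$}. The symbols $Q_n,\kappa_n,\sigma_n,\Psi_n$ refer to the pair $\Omega_n,\Omega_{n+1}$. With the new numbering,
\begin{equation}\label{growth}
x_{n+1}\ge e^{\sqrt{x_n}},\qquad \tau_n\ge c\sqrt{x_n},\qquad Q_n\ge\tfrac12e^{\sqrt{x_n}}.
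\end{equation}
In particular, $x_n$ eventually exceeds any fixed iterated exponential of $n$. By~\eqref{high}, $y_{n+1}\ge2K\kappa_n$ on $\overline V$.
\begin{lemma}\label{limit}
We have $g_n\ge g_V$ on $V$, and $g_n(z)\to0$ for $z\in\Lambda$.
\end{lemma}
\begin{proof}
The first claim holds because $V\subset\Omega_n$. Let $z\in\Lambda$ and $\eps>0$. For large $n$, the complement of $\{y_n>1\}$ is a continuum that contains a fixed exit disk and an exit disk in $D(z,\eps)$. Beurling's estimate gives $g_n(z)\le1/q_n+C\sqrt\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{upper}
Fix $s>1$ and choose $\delta\in(0,1/4)$ with $s(1-\delta)\ge1+2\delta$. Let $b_n$ be the minimum of $y_n$ on $\overline V$. For $z\in\Lambda$ put
\[
u_n(z)=2+\lfloor y_n(z)-b_n\rfloor,\qquad R_n(z)=\frac{\kappa_n}{M_n(y_n(z))}.
\]
We call $(u_1,\dots,u_n)$ the \emph{itinerary} of $z$. Let $\Delta_n(z,\rho)$ be the set of points within distance $\rho$ of $z$ in the chart of $\Omega_n$. Lemma~\ref{profile}$(c)$, \eqref{inside} and~\eqref{growth} give
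\begin{equation}\label{R}
R_n\ge c\exp(c\min\{y_n,\tau_n\})\ge c\exp(c\sqrt{x_n}).
\end{equation}
Lemma~\ref{comp}$(a)$ and Lemma~\ref{profile}$(a)$ give
\begin{equation}\label{r}
r_{n+1}\le C\,\frac{r_n(z)}{R_n(z)}\quad\text{on }\Delta_n(z,2)\cap\{y_{n+1}\ge K\kappa_n\}.
\end{equation}

\begin{lemma}\label{length}
Let $z\in\Lambda$ and $Y\ge K\kappa_n$. Then the part of the curve $y_{n+1}=Y$ in $\Delta_n(z,2)$ has length at most $Cr_n(z)$.
\end{lemma}
\begin{proof}
We work in the chart of $\Omega_n$. By Lemma~\ref{comp}$(a)$, the suitably oriented curve has its tangent within angle $1/9$ of $X_n$. Consider its crossings with a generic horizontal or vertical segment in the disk. They alternate in direction, since the curve is a Jordan curve. So between two crossings at angles of at least $\pi/4$, the function $\arg X_n$ varies by at least $\pi/4-2/9$. By Lemma~\ref{profile}$(d)$ there are at most $C$ such crossings. At each point the curve makes an angle of at least $\pi/4$ with one of the two directions. Integrating over the segments bounds its length in the chart, and Koebe's theorem finishes the proof.
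\end{proof}

\begin{lemma}\label{cover}
The set of points of $\Lambda$ with a given itinerary $(u_1,\dots,u_n)$ can be covered by sets $\Delta_n(z_i,1)$, centered in this set, with $\sum_i r_n(z_i)\le C^n$.
\end{lemma}
\begin{proof}
For $n=1$ this follows from compactness. Given a set $\Delta_n(z,1)$ of the cover and a value $u_{n+1}$, consider the points in it with the extended itinerary. Choose among them a maximal family $(z_i)$ that is $1$-separated in the chart of $\Omega_{n+1}$. The sets $\Delta_{n+1}(z_i,2)$ have bounded overlap, and they lie in $\Delta_n(z,2)$ by~\eqref{R} and~\eqref{r}. Each contains an arc of length at least $cr_{n+1}(z_i)$ of the curve $y_{n+1}=b_{n+1}+u_{n+1}-2$. Hence $\sum_i r_{n+1}(z_i)\le Cr_n(z)$ by Lemma~\ref{length}.
\end{proof}

Call an index $j$ \emph{low} for an itinerary if $b_j+u_j-2<\tau_j$, and put
\[
P_n=\prod_{j<n,\ j\text{ low}}u_j.
\]
If $j$ is not low, Lemma~\ref{comp}$(c)$ shows that $u_{j+1}$ determines $u_j$ up to a bounded error. Summing successively over $u_1,u_2,\dots,u_n$, we obtain
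\begin{equation}\label{count}
\sum(P_nu_n)^{-1-\delta}\le C^n,
\end{equation}
where the sum runs over all itineraries of length $n$ that occur.

Call $n$ \emph{dominant} for $z$ if $u_n^\delta\ge e^{2n^2}P_n^2$, and \emph{thin} for $z$ if
\[
u_{n+1}\le R_n\exp(-u_n^{1-\delta}).
\]
\begin{lemma}\label{head}
If $z\in\Lambda$ has infinitely many dominant indices, then infinitely many indices are both dominant and thin.
\end{lemma}
\begin{proof}
Suppose not. Let $n$ be a large dominant index such that no $m\ge n$ is both dominant and thin. We first show by induction that every $m\ge n$ is dominant, and hence not thin.

Let $m$ be dominant. If $\tau_m\ge u_m/4$, then $R_m\ge ce^{cu_m}$ by~\eqref{R}. As $m$ is not thin, $u_{m+1}\ge e^{cu_m}$, so $m+1$ is dominant. If $\tau_m<u_m/4$, then $m$ is not low and $P_{m+1}=P_m$. Compare $z$ with a point of $\overline V$ where $y_m=b_m$, using Lemma~\ref{comp}$(c)$. This gives $u_{m+1}\ge Q_mu_m/2$, and $m+1$ is dominant by~\eqref{growth}.

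Now choose $z'\in V$ with $y_n(z')<b_n+1$, and put $v_m=y_m(z)-y_m(z')$. We claim that
\begin{equation}\label{lead}
v_m\ge u_m^{1-\delta/2}\quad\text{for all }m\ge n.
\end{equation}
This holds for $m=n$. Assuming it for $m$, we distinguish two cases.

\emph{Case} 1: $\tau_m-y_m(z')\le v_m/2$. Then Lemma~\ref{comp}$(c)$ gives $v_{m+1}\ge Q_mv_m/4$. Applied to $z$ and a point of $\overline V$ where $y_{m+1}=b_{m+1}$, it also gives $u_{m+1}\le CQ_mu_m$. Since $Q_m$ is large, \eqref{lead} holds for $m+1$.

\emph{Case} 2: $\tau_m-y_m(z')>v_m/2$. Then $M_m(y_m(z'))\ge ce^{cv_m}M_m(y_m(z))$ by Lemma~\ref{profile}$(c)$. By Lemma~\ref{comp}$(b)$, and since $m$ is not thin,
\[
y_{m+1}(z')\le CR_m(z)e^{-cv_m}\le u_{m+1}/4.
\]
Hence $v_{m+1}\ge u_{m+1}/2$, and again~\eqref{lead} holds for $m+1$.

By~\eqref{lead} we have $g_m(z)>g_m(z')\ge g_V(z')>0$ for all $m\ge n$. This contradicts Lemma~\ref{limit}.
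\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Consider first the points $z\in\Lambda$ with only finitely many dominant indices. For large $n$ they satisfy $\log u_n\le C(n^2+\log P_n)$, and always $P_{n+1}\le P_nu_n$. So $\log(P_nu_n)$ grows at most exponentially in $n$, and $P_nu_n\le x_{n-1}^{1/10}$ for large $n$. By~\eqref{count}, at most $C^nx_{n-1}^{1/5}$ itineraries of length $n$ have this property. Cover the corresponding sets as in Lemma~\ref{cover}. By~\eqref{R} and~\eqref{r}, $\log(1/r_n)\ge c\sqrt{x_{n-1}}$. Thus the sum of $h_s(\diam)$ over these covers is at most $C^nx_{n-1}^{1/5-1/2}$. This is summable in $n$, so these points form a null set by Lemma~\ref{measure}.

Next fix an itinerary for which a large $n$ is dominant, and a set $\Delta_n(z_i,1)$ of its cover. Let $z$ be a point of this set, with this itinerary, for which $n$ is thin. Move $z$ vertically down, in the chart of $\Omega_{n+1}$, to the curve $y_{n+1}=b_{n+1}$. By~\eqref{r} this path stays in $\Delta_n(z_i,2)$ and has length at most
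\[
\rho=Cr_n(z_i)\exp(-u_n^{1-\delta}).
\]
By Lemma~\ref{length}, all such $z$ are therefore covered by $Cr_n(z_i)/\rho$ disks of radius $2\rho$. The sum of $h_s(\diam)$ over these disks is at most
\[
Cr_n(z_i)u_n^{-s(1-\delta)}\le Cr_n(z_i)e^{-2n^2}(P_nu_n)^{-1-\delta}.
\]
Summing over $i$ and over the itineraries gives at most $C^ne^{-2n^2}$, by Lemma~\ref{cover} and~\eqref{count}. This is summable in $n$. By Lemmas~\ref{head} and~\ref{measure}, the remaining points of $\Lambda$ also form a null set.

Thus $\HH^{h_s}(\Lambda)=0$. As $\Lambda$ is a non-degenerate continuum, it has dimension $1$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{lower}
Let $\alpha$ be as in Theorem~\ref{thm2}. In the notation of section~\ref{prelim}, $\log(1/\alpha_{n+1})\asymp\alpha_n^{-1/2}$, so $\alpha$ is a Brjuno number. If $n$ is large and $x_n\le\frac14\log(1/\alpha_n)$, then
\[
x_{n+1}\le\alpha_n^{-1/4}\le\tfrac14\log(1/\alpha_{n+1}).
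\]
Hence $\alpha$ is not a Herman number, and all large indices are resonant. Returning to the notation of section~\ref{compare}, and writing $\ell_n=\log(1/\theta_n)$, we have
\[
\kappa_n=1,\qquad Q_n\asymp1/\theta_n,\qquad\tau_n\asymp\ell_n,\qquad\ell_{n+1}\asymp\theta_n^{-1/2}.
\]
Put
\[
I_n=\{y\colon\theta_n^{0.9}\le M_n(y)\le\theta_n^{0.8}\}.
\]
By Lemma~\ref{profile}, this is an interval of length at least $c\ell_n$, contained in $[c\ell_n,C\ell_n]$.
\begin{lemma}\label{finger}
For large $n$ we have $\sigma_n=\tau_n+O(1)$, and $y_n$ takes every value in $I_n$ on the curve $\Gamma=\{y_{n+1}=2K\}$.
\end{lemma}
\begin{proof}
We omit the index $n$ and replace the index $n+1$ by a tilde. We claim that $M(y)>\theta^{0.7}$ somewhere on $\Gamma$. Suppose this fails for arbitrarily large $n$. Then $M(y)\le\theta^{0.7}$ on all of $\{\tilde y\ge2K\}$.

Choose $\tilde w_0$ with $\im\tilde w_0=2K+2$ and $|\tilde X(\tilde w_0)|\ge c$, which is possible by Lemma~\ref{profile}$(a)$. Write $\tilde q=aq+q'$ with $0\le q'<q$, so that $a\le1/\theta$. Put $w_0=\Psi(\tilde w_0)$ and $w_i=F^i(w_0)$ for $i\le a$. These points have $\tilde y\ge2K$, so $X$, $X'$ and $X''$ are $O(\theta^{0.7})$ on $D(w_i,1)$. Lemma~\ref{basic} in $\tilde\Omega$ and Lemma~\ref{comp}$(a)$ give
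\[
|(F^i)'(w_0)|\asymp|X(w_i)|/|X(w_0)|.
\]

Fix a large $L$ and let $D=D(w_0,4L|X(w_0)|)$. By induction on $i\le a$, we have $F^i(D)\subset D(w_i,CL\theta^{0.7})$, and $\log(F^i)'$ oscillates by $O(iL\theta^{1.4})=o(1)$ on $D$. Let $H$ be the lift of $f^{\tilde q}$ with $H\circ\Psi=\Psi\circ\tilde F$. It has the form $T_k\circ F^a$, so $H'=H'(w_0)(1+o(1))$ on $D$. Also $X=X(w_0)(1+o(1))$ on $D$. Thus $\Psi$ maps the unit neighborhood of the segment $[\tilde w_0,\tilde w_0+iL]$ into $D$, with $|\Psi'|\asymp|X(w_0)|$.

Near $\tilde w_0+iL$ we have $\tilde X=O(e^{-cL})$ by Lemma~\ref{profile}$(c)$. So at $w=\Psi(\tilde w_0+iL)$,
\[
|H(w)-w|\le Ce^{-cL}|X(w_0)|\quad\text{and}\quad H'(w)=1+O(e^{-cL}).
\]
Integrating $H'-1$ from $w$ to $w_0$ gives
\[
|H(w_0)-w_0|\le(CLe^{-cL}+o(1))|X(w_0)|.
\]
But the left side is comparable to $|\tilde X(\tilde w_0)X(w_0)|\ge c|X(w_0)|$. For large $L$ this is a contradiction, and the claim is proved.

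At the point given by the claim we have $y<\tau$, so Lemma~\ref{comp}$(c)$ gives $\sigma=\tau+O(1)$. By the maximum principle $y\ge\sigma$ somewhere on $\Gamma$, and there $M(y)\le C\theta$. As $\Gamma$ is connected, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Lemmas~\ref{comp}$(c)$ and~\ref{finger}, $g_m\le g_{m+1}+C\ell_m/q_m$ on $\Lambda$. Summing over $m\ge n$ and using Lemma~\ref{limit}, we get $y_n\le C_1\ell_n$ on $\Lambda$ for some constant $C_1$. By connectedness,
\begin{equation}\label{top}
\{y_n>C_1\ell_n\}\subset V.
\end{equation}

A \emph{cell} of level $n$ is a set $\Phi_n(D(w,5))$ with $\im w\in I_n$. We define its children as follows. By Lemmas~\ref{finger} and~\ref{basic}, the disk $D(w,1)$ contains a point where $|y_{n+1}-2K|\le\eta$. Put $R=1/M_n(\im w)$. By Lemma~\ref{profile}$(d)$, the level curve of $y_{n+1}$ through that point contains a point $w_1=\Psi_n(\tilde w_1)\in D(w,2)$ with $|X_n(w_1)|\asymp1/R$. On a disk of small fixed radius about $w_1$ we have $|X_n/X_n(w_1)-1|\le1/10$. So by Lemma~\ref{comp}$(a)$ there is a constant $c_1$ such that $\Psi_n$ maps the square
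\[
\Sigma=\{\tilde w_1+a+ib\colon0\le a,b\le c_1R\}
\]
into $D(w,3)$, multiplying distances by factors comparable to $1/R$.

Note that $R\ge\theta_n^{-0.8}$ is much larger than $\ell_{n+1}$. The children are the cells of level $n+1$ whose disks lie in $\Sigma$ and are centered on the lattice $\tilde w_1+20(\Z+i\Z)$. They are disjoint. They form $\asymp\ell_{n+1}$ rows of $\asymp R$ cells each, and on them $r_{n+1}\asymp r_n/R$. Also, the parent cell meets $V$, by~\eqref{top} applied to the top of $\Sigma$.

Start with one cell of a large level $n_1$, and let $Y$ be the resulting Cantor set. Each $z\in Y$ lies in $\overline V$ and satisfies $g_n(z)\le C\ell_n/q_n\to0$. So $Y\subset\Lambda$ by Lemma~\ref{limit}. Define a probability measure $\mu$ on $Y$ by dividing the mass of each cell equally among its children. The cell of level $n$ containing $z$ then has mass at most
\[
\frac{C^nr_n(z)}{\ell_{n_1+1}\cdots\ell_n}.
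\]

Let $z\in Y$ and $c_2r_{n+1}(z)<t\le c_2r_n(z)$, where $c_2$ is a small constant. Then $D(z,t)$ lies in the cell of level $n$ containing $z$. It meets at most $C\ell_{n+1}t/r_{n+1}(z)$ children of that cell. Hence
\[
\mu(D(z,t))\le\frac{C^nt}{\ell_{n_1+1}\cdots\ell_n}.
\]
On the other hand, $\log(1/t)\le C(\ell_1+\dots+\ell_n)\le C\ell_n$. It follows that
\[
\frac{\mu(D(z,t))}{h_1(t)}\le\frac{C^n}{\ell_{n-1}}\to0,
\]
and Lemma~\ref{measure} gives $\HH^{h_1}(\Lambda)=\infty$.
\end{proof}

\begin{remark}
Let $f(z)=e^{2\pi i\alpha}z+z^2$ and let $U$ be its Siegel disk at $0$. If $\alpha$ is a Herman number, then the critical point lies on $\partial U$ by~\cite{Herman}. So by Theorem~\ref{thm1}, $\partial U$ has dimension $1$ whenever it does not contain the critical point. If $\alpha$ is moreover of high type, then the postcritical set has dimension $2$ by~\cite{CDY}. This dimension is thus carried entirely by its part outside $\overline U$.

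Our argument rests on~\eqref{inside}, which keeps $\partial U$ away from the critical points. It gives no information for Herman numbers, where by~\cite{GJ} the dimension can exceed $1$.
\end{remark}

\end{document}
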